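\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cB}{\mathcal B}

\begin{document}

\title{\bf Existence and drag of steady subsonic flows of an inviscid heat-conducting gas past a body of revolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} We prove that d'Alembert's paradox fails for a gas that conducts heat but has no viscosity. For every smooth insulated body of revolution diffeomorphic to a ball, we construct classical steady solutions of the three-dimensional Euler--Fourier system that are uniform upstream. The construction applies to a given gas at low speed, and to every speed below the isothermal critical speed if the P\'eclet number is small. The flows have no shock, vortex sheet or separation, yet their drag is strictly positive. We express the drag exactly through the entropy production and the wake, and find its leading term. At low speed it is proportional to the fifth power of the speed, with a constant that is computed for the sphere.

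\bigbreak\noindent{\bf AMS Subject Classification:} 35Q31; 76G25; 76N10; 35M32

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

A body in a steady uniform stream of ideal fluid feels no drag. This is d'Alembert's paradox; see \cite{Bi,GPF} for its history. The ideal model of a gas omits both viscosity and heat conduction, and the paradox is usually blamed on the first omission. If only heat conduction is restored, steady motion is governed by the Euler--Fourier system
\begin{equation}\label{EF}
\left\{\begin{array}{l}
\dv(\rho u)=0,\\[1mm]
\dv(\rho u\otimes u)+\nabla p=0,\qquad p=\mathcal R\rho\theta,\\[1mm]
\dv\big(\rho u(c_p\theta+\tfrac12|u|^2)\big)=\kappa\Delta\theta .
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the temperature $\theta$. The constants satisfy $c_p>\mathcal R>0$ and $\kappa>0$.

Let the stream have density $\rho_\infty$, temperature $\theta_\infty$ and velocity $Ue_1$, and let $L$ be a length of the body. We take $\rho_\infty,\theta_\infty,U,L$ as units and put
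\[
\e=\frac{U^2}{\mathcal R\theta_\infty},\qquad k=\frac{\rho_\infty c_pUL}{\kappa},\qquad
\beta=\frac{\mathcal R}{c_p},\qquad \delta=\beta\e k=\frac{\rho_\infty U^3L}{\kappa\theta_\infty}.
\]
Thus $\e$ is the square of the isothermal Mach number and $k$ is the P\'eclet number. In the exterior $\Omega=\R^3\setminus\cB$ of the body, \eqref{EF} becomes
\begin{equation}\label{sys}
\left\{\begin{array}{l}
\dv(\rho u)=0,\qquad \e\rho u\cdot\nabla u+\nabla p=0,\qquad p=\rho\theta,\\[1mm]
\rho u\cdot\nabla\theta-\beta u\cdot\nabla p=k^{-1}\Delta\theta .
\end{array}\right.
\end{equation}
The body is impermeable and insulated. Let $n$ be the unit normal pointing into $\cB$, and write $r=(x_2^2+x_3^2)^{1/2}$ and $u'=(0,u_2,u_3)$. We require
\begin{equation}\label{bc}
\left\{\begin{array}{ll}
u\cdot n=0,\quad \partial_n\theta=0&\text{on }\partial\Omega,\\[1mm]
(\rho,\theta,u')\to(1,1,0)&\text{as }|x|\to\infty,\\[1mm]
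u_1\to1&\text{as }x_1\to-\infty\text{ and as }r\to\infty .
\end{array}\right.
\end{equation}
The drag is $\rho_\infty U^2L^2D$, where
\[
D=\frac1\e\int_{\partial\Omega}(p-1)\,n_1\,{\rm d}S .
\]
We ask whether \eqref{sys}--\eqref{bc} has a solution, and whether $D$ vanishes.

We first recall what is known when $\kappa=0$. Subsonic irrotational flows past a body were constructed by Shiffman \cite{Sh} and Bers \cite{Be} in the plane, and by Finn and Gilbarg \cite{FG} and Dong and Ou \cite{DO} in space. Their drag is zero \cite{FG}, and their low Mach number limit was justified in \cite{LWX}. Rotational subsonic flows were obtained by Xie and Xin \cite{XX} in nozzles, by Chen, Du, Xie and Xin \cite{CDXX} past a wall or a symmetric profile, and recently by Wang, Wang and Wang \cite{WWW} past an axisymmetric obstacle. In these works the vorticity comes from the upstream data. The Bernoulli function is constant on streamlines, so the system reduces to one equation for the stream function. This reduction is lost when $\kappa>0$, because vorticity is then created throughout the flow.

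For $\kappa>0$, the closest rigorous results known to us involve one space variable. They include global radial solutions of the time-dependent problem \cite{LZ}, one-dimensional steady nozzle flows \cite{J}, and the inviscid limit of radial steady states \cite{H}. All these flows are irrotational. On the physical side, Oswatitsch \cite{O} related drag to the flux of entropy. Losses caused by internal relaxation in an inviscid gas were studied by Kantrowitz \cite{Ka} and, in linearized theory, by Vincenti \cite{V}. These works suggest that a solution of \eqref{sys}--\eqref{bc} should have drag. To our knowledge, however, no solution has been shown to exist for any body. We prove existence and positive drag for bodies of revolution.

\subsection{Main results}

Throughout, $\cB$ is compact, has smooth boundary, is diffeomorphic to a ball, and is invariant under rotations about the $x_1$-axis. Its boundary meets the axis at two poles $P_\pm$. Neither convexity nor slenderness is assumed.

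The reference state is the isothermal potential flow
\begin{equation}\label{pot}
\begin{gathered}
u_0=\nabla\phi_0,\qquad h_0=\tfrac12(1-|u_0|^2),\qquad \rho_0={\rm e}^{\e h_0},\qquad m_0=\rho_0u_0,\\
\dv m_0=0,\qquad u_0\cdot n=0,\qquad \phi_0-x_1\in L^6(\Omega),\qquad u_0-e_1\in L^2(\Omega).
\end{gathered}
\end{equation}
By \cite{FG,DO} (see also \cite{LWX}), there is a critical number $\e_*=\e_*(\cB)\in(0,1]$ with the following properties. For $0\le\e<\e_*$, problem \eqref{pot} has a unique solution with $\sup_\Omega\e|u_0|^2<1$. This supremum is continuous in $\e$ and takes all values in $[0,1)$.

\begin{theorem}[Existence]\label{T1}
Let $0<\e_1<\e_*$ and $K>0$. There are $\delta_0,C_0>0$, depending only on $\cB,\e_1,K$, such that for
\[
0<\e\le\e_1,\qquad 0<k\le K,\qquad \delta\le\delta_0,
\]
problem \eqref{sys}--\eqref{bc} has an axisymmetric classical solution with
\[
\|u-u_0\|_{C^{1,1/4}(\overline\Omega)}+\|(\rho-\rho_0,\theta-1)\|_{C^{2,1/4}(\overline\Omega)}\le C_0\delta .
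\]
The flow is subsonic, in the sense that $\e|u|^2<\theta$, and $u$ vanishes only at $P_\pm$. Every streamline that lies neither on the axis nor on the body runs from $x_1=-\infty$ to $x_1=+\infty$.
\end{theorem}

\begin{remark}
Three difficulties arise. First, vortex rings born near the upstream axis are stretched over the body, which halves their H\"older exponent. We compensate with spaces in which the exponent is doubled on the axis. Second, the wake does not decay downstream, although the pressure does. Our velocity norm therefore asks for decay of every first derivative except $\partial_ru_1$. Third, the gas is nearly isothermal at distances much smaller than $1/k$ and nearly adiabatic at much larger ones. So the coupling between compression and temperature is not small at low frequencies, and it has to be inverted uniformly in $k$.
\end{remark}

Let $\psi$ be the Stokes stream function of $\rho u$, so that $2\pi\psi$ is the mass flux inside a stream surface. Let $T_0$ be the decaying solution, constructed in Lemma \ref{Lscalar}, of
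\begin{equation}\label{T0}
-\Delta T_0+k\,m_0\cdot\nabla T_0=m_0\cdot\nabla h_0\ \text{ in }\Omega,\qquad \partial_nT_0=0\ \text{ on }\partial\Omega,
\end{equation}
and set $\mathcal E(\e,k)=\int_\Omega|\nabla T_0|^2{\rm d}x$.

\begin{theorem}[Positive drag]\label{T2}
For the solution of Theorem \ref{T1}, the velocity on each streamline with $\psi>0$ has a downstream limit $W_+(\psi)e_1$, and
\begin{equation}\label{drag}
D=2\pi\int_0^\infty(1-W_+)\,{\rm d}\psi
=\frac1\delta\int_\Omega\frac{|\nabla\theta|^2}{\theta^2}\,{\rm d}x+\pi\int_0^\infty(1-W_+)^2\,{\rm d}\psi>0 .
\end{equation}
Moreover, with $c,C>0$ depending only on $\cB,\e_1,K$,
\begin{equation}\label{asym}
|D-\delta\,\mathcal E(\e,k)|\le C\delta^2,\qquad c\le\mathcal E(\e,k)\le C .
\end{equation}
\end{theorem}

\begin{remark}
Identity \eqref{drag} is an exact form of Oswatitsch's relation \cite{O}. Its two terms represent the entropy production and the kinetic energy left in the wake. Since $W_+\not\equiv1$, the velocity does not return to $e_1$ downstream.
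\end{remark}

\begin{theorem}[The case of low speed]\label{T3}
Fix the gas, the body, $\rho_\infty$ and $\theta_\infty$. For all sufficiently small $U>0$ there is a steady flow past the body, with drag
\[
\big(\mathcal E(0,0)+o(1)\big)\frac{\rho_\infty^2L^3U^5}{\kappa\,\theta_\infty}\qquad\text{as }U\to0 .
\]
For a sphere of radius $L$ one has $\mathcal E(0,0)=\dfrac{74057\,\pi}{435600}\approx0.534$.
\end{theorem}

\begin{remark}
We do not claim uniqueness. Axial symmetry is used in an essential way, and the limit $k\to\infty$ at fixed $\e$ is not covered.
\end{remark}

\subsection{Notations}

The symbols $\lesssim$ and $\sim$ hide constants that depend only on $\cB,\e_1,K$. We write $\jb{s}=(1+|s|^2)^{1/2}$, $x^\perp=(0,-x_3,x_2)$ and
\[
d(x)=\min\{1,|x-P_-|,|x-P_+|\},\qquad \|f\|_{L^p_*}=\|\jb{x}^{1/8}f\|_{L^p}.
\]
An axisymmetric vector field is always understood to have no swirl. If it is continuous and tangent to $\partial\Omega$, it vanishes at $P_\pm$. A field $f(x_1,r)x^\perp$ is called azimuthal. The meridian section of $\Omega$ in $\{r>0\}$ is denoted by $\Pi$. Both $\Omega$ and $\Pi$ are simply connected. We fix a smooth radial cutoff $\chi$ that vanishes near $\cB$, equals $1$ near infinity, and is supported where $m_{0,1}\ge3/4$.

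Section 2 introduces the function spaces and the perturbation equations. Theorem \ref{T1} is proved in Section 3, and Theorems \ref{T2} and \ref{T3} in Section 4. The Appendix contains the properties of the spaces and the uniform bounds for \eqref{pot}.

\section{Reformulations}

Put $p={\rm e}^{\e h}$ and $\theta=1+\delta T$, so that $\rho={\rm e}^{\e h}/\theta$. Then \eqref{sys} is equivalent to
\begin{equation}\label{ref}
\left\{\begin{array}{l}
\dv u+\e u\cdot\nabla h-\delta\theta^{-1}u\cdot\nabla T=0,\\[1mm]
u\cdot\nabla u+\theta\nabla h=0,\\[1mm]
-\Delta T+k\rho u\cdot\nabla T=\theta\rho u\cdot\nabla h .
\end{array}\right.
\end{equation}
We look for a solution of the form
\begin{equation}\label{ansatz}
\begin{gathered}
u=u_0+w,\qquad h=h_0+\tilde h,\qquad T=T_0+\tau,\\
w=v+\nabla\varphi,\qquad \dv v=0,\qquad \tilde h=\eta-u_0\cdot\nabla\varphi,
\end{gathered}
\end{equation}
with $v\cdot n=\partial_n\varphi=\partial_n\tau=0$ on $\partial\Omega$. The second equation of \eqref{ref} becomes
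\begin{equation}\label{A}
\nabla\eta+A=0,\qquad A=u_0\cdot\nabla v+v\cdot\nabla u_0+w\cdot\nabla w+\delta T\nabla h .
\end{equation}
Let $a=\rho_0(I-\e u_0\otimes u_0)$, which is uniformly positive definite, and let $c_0=a(k\nabla T_0-\nabla h_0)$. The first equation, multiplied by $\rho_0$, and the third become
\begin{equation}\label{cpl}
\left\{\begin{array}{l}
-\dv(a\nabla\varphi)+\delta\,m_0\cdot\nabla\tau=F,\\[1mm]
-\Delta\tau+k\,m_0\cdot\nabla\tau+m_0\cdot\nabla(u_0\cdot\nabla\varphi)+c_0\cdot\nabla\varphi=f,
\end{array}\right.
\end{equation}
where
\begin{equation}\label{Ff}
\begin{split}
F={}&v\cdot\nabla\rho_0+\e m_0\cdot\nabla\eta+\e\rho_0w\cdot\nabla\tilde h-\delta m_0\cdot\nabla T_0-\delta(\rho_0u/\theta-m_0)\cdot\nabla T,\\
f={}&m_0\cdot\nabla\eta+(\theta\rho u-m_0)\cdot\nabla\tilde h-k(\rho u-m_0)\cdot\nabla\tau\\
&+(\theta\rho u-m_0-a\nabla\varphi)\cdot\nabla h_0-k(\rho u-m_0-a\nabla\varphi)\cdot\nabla T_0 .
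\end{split}
\end{equation}
As usual for axisymmetric flow \cite{UY}, we divide the vorticity by $r$. If $\dv(\rho u)=0$ and $\curl u=\delta\rho q\,x^\perp$, then off the axis
\begin{equation}\label{vort}
\curl(u\cdot\nabla u+\theta\nabla h)=\delta(\rho u\cdot\nabla q-g)x^\perp,\qquad
g=\frac{\partial_rT\,\partial_1h-\partial_1T\,\partial_rh}{r}.
\end{equation}
Note that $gx^\perp=\nabla h\times\nabla T$.

We now define the spaces. Let $\hat x_i=x_i/\jb r$ for $i=2,3$. For an integer $j\ge0$ and $y\in\R^3$, set
\[
|f|_{j,y}=\inf\big\{\|f_1\|_{C^{j,1/2}}+\|f_2\|_{C^{j,1/4}}+\|f_3\|_{C^{j,1/4}}\big\}.
\]
The norms are taken on $B_1(y)$, and the infimum is over all decompositions
\[
f=f_1+\hat x_2f_2+\hat x_3f_3\quad\text{in }\Omega\cap B_1(y).
\]
For $p<\infty$, the norm of $f$ in $Y^j_p$ is the $L^p_*$ norm of $y\mapsto|f|_{j,y}$. Its norm in $Y^j_\infty$ is $\sup_y|f|_{j,y}$. The same notation is used on $\R^3$. We use the elementary properties in Lemma \ref{LY} freely. Put $\cW=Y^0_2+\jb r^{-1}Y^0_\infty$ and
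\begin{align*}
\|z\|_\cV&=\|z\|_{Y^1_\infty}+\|z'\|_{Y^1_2}+\|(\partial_1z,\nabla z')\|_{Y^0_{6/5}}+\|\nabla z_1\|_\cW,\\
\|h\|_\cH&=\|h\|_{Y^2_2}+\|\nabla h\|_{Y^1_{6/5}},\\
\|T\|_\cS&=\|T\|_{Y^2_6}+\|\nabla T\|_{Y^1_2}+\|\nabla^2T\|_{Y^0_{6/5}}+k\|\partial_1T\|_{Y^1_{6/5}},\\
\|\lambda\|_\cM&=\|\lambda\|_{Y^1_\infty}+\|\nabla\lambda\|_{Y^0_2}+\|\partial_1\lambda\|_{Y^0_{6/5}} .
\end{align*}
Elements of $\cV,\cH,\cS,\cM$ are axisymmetric. Those of $\cV$ are vector fields tangent to $\partial\Omega$. The space $\cM$ is an algebra, stable under smooth compositions. Since $\delta\le k\le K$,
\[
\|h\|_\cS+\|h\|_\cM\lesssim\|h\|_\cH,\qquad \|\delta T\|_\cM\lesssim\|T\|_\cS .
\]
Lemma \ref{Lpot} gives $\|u_0\|_\cV+\|m_0\|_\cV+\|h_0\|_\cH\lesssim1$.

\begin{lemma}\label{Lprod}
If $\|z\|_\cV\le1$, then $\|\jb r^{-1}z'\|_{Y^0_{6/5}}\lesssim1$ and
\begin{gather*}
\|\lambda z\|_\cV\lesssim\|\lambda\|_\cM,\qquad \|z'\otimes G\|_{Y^0_{6/5}}\lesssim\|G\|_\cW,\\
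\|z\cdot\nabla\tilde z\|_{Y^0_{6/5}}+\|\partial_iz_j\,\partial_j\tilde z_i\|_{Y^0_{6/5}}\lesssim\|\tilde z\|_\cV,\\
\|z\cdot\nabla h\|_{Y^1_{6/5}}\lesssim\|h\|_\cH,\qquad k\|z\cdot\nabla T\|_{Y^1_{6/5}}\lesssim\|T\|_\cS .
\end{gather*}
\end{lemma}

\begin{proof}
Axial symmetry gives $|z'|\le r|\nabla z'|$. This bounds the local $C^1$ norm of $\jb r^{-1}z'$ and proves the first claim. The others follow from it, from $Y^j_2\cdot Y^j_2\subset Y^j_{6/5}$, and from $z\cdot\nabla=z_1\partial_1+z'\cdot\nabla$. Every product $\partial_iz_j\,\partial_j\tilde z_i$ has a factor in $Y^0_{6/5}$: the first if $j\ne1$, and the second if $j=1$.
\end{proof}

The main step is the following statement.

\begin{proposition}\label{P}
If $\delta_0$ is small, system \eqref{ref} has a solution satisfying \eqref{bc} and
\[
\|u-u_0\|_\cV+\|\rho u-m_0\|_\cV+\|h-h_0\|_\cH+\|T-T_0\|_\cS\lesssim\delta .
\]
\end{proposition}

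\section{Existence of steady flows}

We alternate a transport equation for the vorticity with elliptic problems, as Alber \cite{Al} did for incompressible flows without stagnation points.

\subsection{The streamlines}

The stream function of a solenoidal field $m\in\cV$ is defined by $\partial_r\psi=rm_1$, $\partial_1\psi=-rm_r$ and $\psi=0$ on $\partial\Pi$. Let $\psi_0$ be that of $m_0$.

\begin{lemma}\label{Lbase}
One has $|u_0|\sim d$ and $\psi_0\sim r^2\min\{1,\operatorname{dist}(x,\cB)\}$.
\end{lemma}

\begin{proof}
The function $\psi_0$ is smooth in $(x_1,r^2)$ and vanishes for $r=0$. So $V=\psi_0/r^2$ is smooth in these variables, and $V\to1/2$ at infinity by Lemma \ref{Lpot}. Since $\curl u_0=0$,
\[
\partial_1\Big(\frac{\partial_1\psi_0}{\rho_0r}\Big)+\partial_r\Big(\frac{\partial_r\psi_0}{\rho_0r}\Big)=0,
\]
and the maximum principle gives $\psi_0>0$ in $\Pi$. Following Weinstein \cite{W}, regard $V$ as a function on the exterior of the body of revolution in $\R^5$ with the same profile. There
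\[
\Delta_{\R^5}V-\nabla\log\rho_0\cdot\nabla V-2r^{-1}(\partial_r\log\rho_0)V=0 .
\]
The coefficients are bounded, $V\ge0$, and $V=0$ on the body. By the strong maximum principle and Hopf's lemma, $V>0$ outside the body and $\partial_nV\ne0$ on it. Now $m_{0,1}=2V+r\partial_rV$ and $m_{0,r}=-r\partial_1V$. Hence $m_0\ne0$ on $\partial\Pi\setminus\{P_\pm\}$, and $\nabla m_0(P_\pm)=\partial_1V(P_\pm)\operatorname{diag}(2,-1,-1)$ is invertible.

Suppose that $\psi_0$ has a critical point $Q\in\Pi$, with value $s>0$. By the Hartman--Wintner theorem \cite{HW}, $Q$ is surrounded by at least four sectors on which $\psi_0-s$ alternates in sign. Every component of $\{\psi_0>s\}$ is unbounded, by the maximum principle. This set is therefore connected, because $\partial_r\psi_0\sim r$ far from the body. Joining two positive sectors within it, we obtain a Jordan curve through $Q$ on which $\psi_0\ge s$ and which encloses a negative sector. This contradicts the minimum principle.

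Both equivalences follow. They are uniform for $\e\in[0,\e_1]$ by Lemma \ref{Lpot}.
\end{proof}

Call $m\in\cV$ \emph{admissible} if $\dv m=0$ and $\|m-m_0\|_\cV\le\nu$, where $\nu>0$ is a small fixed constant. Put
\[
d_\sigma=\min\{1,|\sigma-\phi_0(P_-)|,|\sigma-\phi_0(P_+)|\}^{1/2}.
\]

\begin{lemma}\label{Lcoord}
Let $m$ be admissible and $J=m\cdot u_0$. Then $(\sigma,\psi)=(\phi_0,\psi)$ maps $\Pi$ diffeomorphically onto $\R\times(0,\infty)$. In these coordinates
\begin{equation}\label{coord}
\begin{gathered}
m\cdot\nabla=J\partial_\sigma,\qquad {\rm d}\sigma\,{\rm d}\psi=rJ\,{\rm d}x_1{\rm d}r,\qquad |\partial_\psi z|\lesssim\frac{|\nabla z|}{rd},\\
J\sim d^2,\quad|\nabla J|\lesssim d,\quad \psi\lesssim r^2d,\quad\jb\psi\sim\jb r^2,\quad|\sigma-x_1|\lesssim1,\quad d\gtrsim d_\sigma .
\end{gathered}
\end{equation}
If $z\in L^3(\Omega)\cap W^{1,1}_{\rm loc}(\overline\Omega)$ and $m\cdot\nabla z\in L^1(\Omega)$, then
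\begin{equation}\label{flux}
\int_\Omega m\cdot\nabla z\,{\rm d}x=0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $m-m_0$ vanishes at the poles, $|m-m_0|\lesssim\nu d$. Thus $J/(m_0\cdot u_0)\in[1/2,2]$. The Jacobian of $(\phi_0,\psi)$ is $rJ>0$. For $m=m_0$ this map is proper by Lemma \ref{Lbase}, so it is a diffeomorphism. For general $m$ we have ${\rm d}\psi/{\rm d}\psi_0=J/(m_0\cdot u_0)$ on each curve $\phi_0=\sigma$. Hence $\psi\sim\psi_0$, and the map is again a diffeomorphism. The relations \eqref{coord} follow from Lemma \ref{Lbase} and $|\phi_0-\phi_0(P_\pm)|\lesssim|x-P_\pm|^2$.

For \eqref{flux}, take $\zeta\in C_c^\infty(\R)$ equal to $1$ near $0$. Since $m\cdot\nabla\psi=0$, integration by parts gives, for $R,S\ge1$,
\[
\Big|\int_\Omega\zeta(\psi/R)\zeta(x_1/S)\,m\cdot\nabla z\,{\rm d}x\Big|\lesssim S^{-1}(RS)^{2/3}\|z\|_{L^3}.
\]
Let $S\to\infty$ and then $R\to\infty$.
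\end{proof}

\subsection{Estimates of the temperature and the potential part}

Let $Z_k$ be the space of functions with $\partial_nz=0$ on $\partial\Omega$ and
\[
\|z\|_{Z_k}=\|z\|_{L^6_*}+\|\nabla z\|_{L^2_*}+\|(\nabla^2z,k\partial_1z)\|_{L^{6/5}_*}<\infty .
\]
As in the theory of the Oseen equations \cite{G}, we use the symbols
\begin{equation}\label{symb}
\frac{\xi_i\xi_j}{|\xi|^2+{\rm i}k\xi_1},\qquad s(\xi)=\frac{{\rm i}k\xi_1}{|\xi|^2+{\rm i}k\xi_1}.
\end{equation}
The modulus of the denominator is comparable to $|\xi|^2+k|\xi_1|$. So these symbols satisfy the hypothesis of Lemma \ref{Lmult}, uniformly in $k\ge0$.

\begin{lemma}\label{Lscalar}
Let $0\le k\le K$ and $f\in L^{6/5}_*$. The equation $-\Delta z+km_0\cdot\nabla z=f$ has a unique solution in $Z_k$, and $\|z\|_{Z_k}\lesssim\|f\|_{L^{6/5}_*}$. For axisymmetric $f$ one has $\|z\|_\cS\lesssim\|f\|_{Y^0_{6/5}}$. Furthermore, $\|T_0\|_\cH\lesssim1$.
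\end{lemma}

\begin{proof}
The convection term is skew-symmetric. Solving in $\Omega\cap B_R$ with $z=0$ on $\partial B_R$ and letting $R\to\infty$ gives a weak solution with $\|z\|_{L^6}+\|\nabla z\|_{L^2}\lesssim\|f\|_{L^{6/5}}$. Since $m_0-e_1\in L^3_*$, we have $(-\Delta+k\partial_1)(\chi z)\in L^{6/5}_*(\R^3)$. The multipliers \eqref{symb}, the local $W^{2,6/5}$ estimate and \eqref{Sob} give the bound in $Z_k$. For uniqueness, test the equation with $z$ and, if $k>0$, apply \eqref{flux} to $z^2$.

For $y$ far from $\cB$, let $\ell$ be the affine function such that $z-\ell$ and its gradient have mean zero on $B_3(y)$. Then $z-\ell$ solves the same equation with right side $f-km_0\cdot\nabla\ell$. Poincar\'e's inequality, local $W^{2,p}$ estimates and Lemma \ref{LSch} give
\[
|z-\ell|_{2,y}\lesssim\sup_{|y'-y|\le3}|f|_{0,y'}+\|\nabla^2z\|_{L^{6/5}(B_3(y))}+k|\partial_1\ell|+\jb y^{-3}|\nabla\ell| .
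\]
The right side belongs to $L^{6/5}_*$ as a function of $y$. The means $\ell(y)$, $\nabla\ell$ and $k\partial_1\ell$ belong to $L^6_*$, $L^2_*$ and $L^{6/5}_*$ respectively. For bounded $y$ we take $\ell=0$ and use the boundary estimates. This proves the bound in $\cS$.

Finally, extend $T_0$ into $\cB$. The field $-\nabla T_0+km_0T_0-m_0h_0$ is solenoidal in $\Omega$ and tangent to $\partial\Omega$, so its extension by zero is solenoidal. Hence $(-\Delta+k\partial_1)T_0=\dv G$ in $\R^3$, where $G$ is bounded in $\cB$ and
\[
G=m_0h_0-k(m_0-e_1)T_0=O(\jb x^{-3})\quad\text{in }\Omega .
\]
Thus $G\in L^{6/5}_*$. By \eqref{symb} and \eqref{Sob}, $\nabla T_0\in L^{6/5}_*$ and $T_0\in L^2_*$. The local estimate above now bounds $\|T_0\|_\cH$.
\end{proof}

In particular $\|c_0\|_{Y^1_{6/5}}\lesssim1$.

\begin{lemma}\label{Lcpl}
Let $\delta_0$ be small, and let $F\in Y^1_{6/5}$ and $f\in Y^0_{6/5}$ be axisymmetric. Then \eqref{cpl} has a unique solution in $Z_0\times Z_k$, and
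\[
\|(\varphi,\tau)\|:=\|\varphi\|_{L^6_*}+\|\nabla\varphi\|_\cH+\|\tau\|_\cS\lesssim\|F\|_{Y^1_{6/5}}+\|f\|_{Y^0_{6/5}} .
\]
\end{lemma}

\begin{proof}
For $t\in[0,1]$, replace $a$ by $(1-t)I+ta$ and multiply the three coupling terms in \eqref{cpl} by $t$. At infinity this system has constant coefficients, and its Fourier transform is
\[
(|\xi|^2-t\e\xi_1^2)\hat\varphi+{\rm i}t\delta\xi_1\hat\tau=\hat F,\qquad
(|\xi|^2+{\rm i}k\xi_1)\hat\tau-t\xi_1^2\hat\varphi=\hat f .
\]
Eliminating $\hat\tau$ and using $\delta=\beta\e k$, we obtain
\[
Q(\xi)\hat\varphi=\hat F-t\beta\e s\hat f,\qquad Q=|\xi|^2-t\e(1-t\beta s)\xi_1^2 .
\]
Here
\[
|1-t\beta s|=\frac{\big||\xi|^2+{\rm i}(1-t\beta)k\xi_1\big|}{\big||\xi|^2+{\rm i}k\xi_1\big|}\le1,
\]
so $|Q|\ge(1-\e_1)|\xi|^2$ at all frequencies. Lemma \ref{Lmult} therefore applies to $\xi_i\xi_j/Q$, uniformly in the parameters. It bounds first $\nabla^2\varphi$, and then $\nabla^2\tau$ and $k\partial_1\tau$, in $L^{6/5}_*(\R^3)$.

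Apply this estimate after cutting off outside a large ball. There the second-order coefficients are close to their limits in $L^\infty$, and the first-order ones are close to their limits in $L^3$. These errors can be absorbed. In the remaining bounded region, use the $W^{2,6/5}$ estimate for $\varphi$ and then for $\tau$. For a fixed large $R$ we get
\begin{equation}\label{apr}
\|\varphi\|_{Z_0}+\|\tau\|_{Z_k}\lesssim\|(F,f)\|_{L^{6/5}_*}+\|(\varphi,\tau)\|_{W^{1,6/5}(\Omega\cap B_R)} .
\end{equation}

The last term can be dropped if $\delta_0$ is small. Otherwise there are solutions of norm one for which $\delta\to0$, $(F,f)\to0$ and $(t,\e,k)$ converges. A weak limit solves the homogeneous system with $\delta=0$. On $\partial\Omega$ the vector $an=\rho_0n$ is normal, so testing the first equation with $\varphi$ gives $\varphi=0$. Then $\tau=0$ by Lemma \ref{Lscalar}. By Rellich's theorem this contradicts \eqref{apr}.

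For $t=0$ the system is solvable by Lemma \ref{Lscalar}. The method of continuity gives unique solvability for $t=1$.

For the H\"older estimates, subtract affine functions $\ell_1,\ell_2$ from $\varphi,\tau$ as in Lemma \ref{Lscalar}. The additional sources have local norms at most a constant times
\[
k|\partial_1\ell_2|+(\jb y^{-3}+|c_0|_{0,y})(|\nabla\ell_1|+|\nabla\ell_2|),
\]
which is controlled in $L^{6/5}_*$. Locally, $\tau\in W^{2,p}$ implies $\varphi\in W^{3,p}$ by the first equation. The second equation and Sobolev's embedding then improve the exponent for $\tau$. After finitely many steps, $\nabla\tau$ and $\nabla^2\varphi$ are in $C^{1/2}$. We conclude by Lemma \ref{LSch}, applied to $\tau$ with $j=0$ and then to $\varphi$ with $j=1$.
\end{proof}

\subsection{Estimates of the vorticity}

In Lemmas \ref{Ltr} and \ref{Lv} we assume that
\begin{equation}\label{hyp}
\begin{gathered}
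m\text{ is admissible},\qquad \|T\|_\cS+\|h\|_\cH+\|\rho\|_\cM\lesssim1,\qquad \rho\sim1,\\
\partial_1T(P_\pm)=\partial_1h(P_\pm)=0 .
\end{gathered}
\end{equation}
With $g$ as in \eqref{vort}, the solution of $m\cdot\nabla q=g$ that vanishes upstream is
\begin{equation}\label{q}
q(\sigma,\psi)=\int_{-\infty}^\sigma H(\sigma',\psi)\,{\rm d}\sigma',\qquad H=g/J .
\end{equation}

\begin{lemma}\label{Ltr}
The function $q$ belongs to $C^1(\Pi)$, and
\[
\|\jb r^{7/3}q\|_{C^{1/4}(\overline\Omega)}\lesssim1,\qquad |q|\lesssim\jb r^{-7/3}\jb{x_1}^{-1/4}\quad\text{for }x_1\le0 .
\]
\end{lemma}

\begin{proof}
Extend $T$ and $h$ axisymmetrically into $\cB$, and put $N(x)=|\nabla T|_{1,x}|\nabla h|_{1,x}$. On a streamline, $\jb r\sim R:=\jb\psi^{1/2}$. Let $N_i$ be the supremum of $N$ on the part of the streamline where $i\le\sigma\le i+1$. Apply \eqref{ring} to $\nabla T$ with $p=2$ and to $\nabla h$ with $p=6/5$. Since $\ell^{6/5}\subset\ell^2$, the Cauchy--Schwarz inequality gives
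\begin{equation}\label{sum}
\sum_{i\in\mathbb Z}\jb i^{1/4}N_i\lesssim R^{-1/2}R^{-5/6}=R^{-4/3}.
\end{equation}

\emph{The region $\psi\ge1$.} Here $r\sim R$ and $d\sim1$. Hence $|H|+|\nabla H|\lesssim N/R$ and $|\partial_\psi H|\lesssim N/R^2$. Since $|\nabla\psi|\lesssim R$, \eqref{sum} gives $|q|+|\nabla q|\lesssim R^{-7/3}$.

\emph{The region $\psi\le2$.} Here $r\lesssim d\le1$. For $z=T$ or $z=h$, at the point $(x_1,r,0)$,
\[
\frac{\partial_rz}{r}=\partial_3^2z,\qquad
\partial_1\frac{\partial_rz}{r}=\frac{\partial_1\partial_2z}{r},\qquad
\partial_r\frac{\partial_rz}{r}=\frac{\partial_2^2z-\partial_3^2z}{r}.
\]
The last two numerators vanish on the axis. By Lemma \ref{LY}(iii),
\[
|\nabla(\partial_rz/r)|\lesssim r^{-1/2}|\nabla z|_{1,x}.
\]
Also $|\partial_1z|\lesssim d\,|\nabla z|_{1,x}$ by \eqref{hyp}. It follows that $|g|\lesssim Nd$ and $|\nabla g|\lesssim N(1+dr^{-1/2})$. With \eqref{coord} we obtain
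\[
|H|\lesssim Nd^{-1},\qquad |\nabla H|\lesssim N(d^{-2}+d^{-1}r^{-1/2})\lesssim Nd^{-3/2}r^{-1/2}.
\]
Using $r^2\gtrsim\psi/d$, we find
\[
|\partial_\psi H|\lesssim Nd^{-5/2}r^{-3/2}\lesssim Nd^{-7/4}\psi^{-3/4}\lesssim Nd_\sigma^{-7/4}\psi^{-3/4}.
\]
The function $d_\sigma^{-7/4}$ has two singularities of order $7/8$, which are integrable. So \eqref{sum} gives
\[
|q|\lesssim1,\qquad|\partial_\psi q|\lesssim\psi^{-3/4},\qquad|\partial_\sigma q|\lesssim d_\sigma^{-1}.
\]
Thus $q$ is H\"older continuous with exponent $1/4$ in $\psi$ and $1/2$ in $\sigma$. Both coordinates are Lipschitz functions of $x$ in this region, and the first estimate follows. The second follows, in both regions, from the factor $\jb i^{1/4}$ in \eqref{sum}.
\end{proof}

\subsection{Estimates of the solenoidal part and the pressure}

\begin{lemma}\label{Lv}
Let $\omega=\rho q\,x^\perp$. There is a unique field $v$ with
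\[
\dv v=0,\qquad\curl v=\omega,\qquad v\cdot n=0,\qquad|v|\lesssim\jb r^{-1/3}.
\]
It satisfies $\|v\|_\cV\lesssim1$ and tends to zero as $x_1\to-\infty$.
\end{lemma}

\begin{proof}
\emph{Step 1: the whole space.} Extend $\rho q$ into $\cB$ as an axisymmetric $C^{1/4}$ function. Then $\omega$ is solenoidal in $\R^3$. Because of the factor $x^\perp$, Lemma \ref{Ltr} gives $\|\jb r^{4/3}\omega\|_{Y^0_\infty}\lesssim1$. The Biot--Savart integral $\bar v$ of $\omega$ converges absolutely. Indeed, integrating first in $y_1$,
\[
|\bar v(x)|\lesssim\int_{\R^2}\frac{\jb{y'}^{-4/3}}{|x'-y'|}\,{\rm d}y'\lesssim\jb r^{-1/3}.
\]
By approximation with radial cutoffs, $\dv\bar v=0$ and $\curl\bar v=\omega$. Lemma \ref{LSch} gives $\|\bar v\|_{Y^1_\infty}\lesssim1$. The second estimate of Lemma \ref{Ltr} and dominated convergence show that $\bar v\to0$ as $x_1\to-\infty$. Moreover,
\begin{equation}\label{vv}
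-\Delta\bar v'=e_1\times\partial_1\omega,\qquad\partial_1\bar v_1=-\dv\bar v',\qquad\nabla\bar v_1=\partial_1\bar v+e_1\times\omega .
\end{equation}

\emph{Step 2: decay of $\partial_1\omega$.} Off the axis, the transport equation gives
\[
m\cdot\nabla\omega=\big(m\cdot\nabla\log\rho+m_r/r\big)\omega+\rho\nabla h\times\nabla T .
\]
Put $\lambda=\chi/m_1$ and $b=e_1-\lambda m=(1-\chi)e_1-\lambda m'$. Then
\begin{equation}\label{d1}
\begin{gathered}
\partial_1\omega=\partial_j(b_j\omega)+\Lambda\omega+\lambda\rho\,\nabla h\times\nabla T,\\
\Lambda=-\dv b+\lambda\big(m\cdot\nabla\log\rho+m_r/r\big).
\end{gathered}
\end{equation}
This holds in distributions on $\R^3$, since $\omega$ is bounded and the axis has codimension two. The fields $\nabla\lambda$ and $\nabla(\lambda\rho)$ are bounded in $\cW$. By Lemma \ref{Lprod}, $b\otimes\omega$ is bounded in $Y^0_{6/5}$, and the suprema of $|\Lambda|$ and $|\nabla h\times\nabla T|$ on $B_1(y)$ are bounded in $L^{6/5}_*$.

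We claim that, for every test field $\zeta$,
\begin{equation}\label{dual}
|\langle\partial_1\omega,\zeta\rangle|\lesssim M:=\|\jb x^{-1/8}\nabla\zeta\|_{L^6}.
\end{equation}
Write
\[
\lambda\rho\,\nabla h\times\nabla T=\curl(\lambda\rho h\nabla T)-h\nabla(\lambda\rho)\times\nabla T .
\]
The terms $\partial_j(b_j\omega)$ and $\curl(\lambda\rho h\nabla T)$ satisfy \eqref{dual} by H\"older's inequality. The two remaining terms are azimuthal, so they have mean zero on each circle around the axis. In these terms we may subtract from $\zeta$ its mean $\bar\zeta$ on that circle. Poincar\'e's inequality on circles and Morrey's inequality on $B_r(x_1e_1)$ give
\[
\|\jb x^{-1/8}r^{-1}(\zeta-\bar\zeta)\|_{L^6}\lesssim M,\qquad|\zeta-\bar\zeta|\lesssim\jb x^{1/8}r^{1/2}M .
\]
The first bound handles $\Lambda\omega$, since $r\Lambda\omega\in L^{6/5}_*$. The second handles $h\nabla(\lambda\rho)\times\nabla T$, since $h\nabla T\in L^1_*$ and $|\nabla(\lambda\rho)|\lesssim\jb r^{-1/2}$ by Lemma \ref{LY}(iv). This proves \eqref{dual}.

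\emph{Step 3: decay of $\bar v'$.} By the Hahn--Banach theorem, $\partial_1\omega$ is the divergence of a tensor bounded in $L^{6/5}_*$. By Lemma \ref{Lmult}, the first equation of \eqref{vv} has a solution in $L^2_*$ with gradient in $L^{6/5}_*$. It differs from $\bar v'$ by a harmonic field whose means on large balls tend to zero, so it equals $\bar v'$. Now apply the second part of Lemma \ref{LSch} to $\bar v'$ minus its local mean, using \eqref{d1}. This gives
\[
\|\bar v'\|_{Y^1_2}+\|\nabla\bar v'\|_{Y^0_{6/5}}\lesssim1 .
\]
The other identities in \eqref{vv} control the rest of the $\cV$ norm.

\emph{Step 4: the boundary condition.} Set $v=\bar v-\nabla z$, where $z$ is the decaying harmonic function in $\Omega$ with $\partial_nz=\bar v\cdot n$. Lemma \ref{LSch} and the decay $\nabla^jz=O(|x|^{-1-j})$ give $\|v\|_\cV\lesssim1$. The difference of two solutions is a bounded harmonic gradient field, tangent to $\partial\Omega$, whose limit at infinity is zero. Hence it vanishes.
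\end{proof}

\begin{lemma}\label{Lp}
Let $A$ be axisymmetric, with $A,\dv A\in Y^0_{6/5}$ and $A\cdot n=\mu$ on $\partial\Omega$ for some $\mu\in Y^1_\infty$. There is a unique $\eta\in\cH$ such that $\nabla\eta+A$ is solenoidal and tangent to $\partial\Omega$. It satisfies
\[
\|\eta\|_\cH\lesssim\|(A,\dv A)\|_{Y^0_{6/5}}+\|\mu\|_{Y^1_\infty}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{Lmult}, the equation $-\Delta\eta_1=\dv(\chi A)$ has a solution in $\R^3$ with $\eta_1\in L^2_*$ and $\nabla\eta_1\in L^{6/5}_*$. It is harmonic near $\cB$. Let $\eta_2$ be the decaying solution of
\[
-\Delta\eta_2=\dv((1-\chi)A)\ \text{ in }\Omega,\qquad\partial_n\eta_2=-\mu-\partial_n\eta_1 .
\]
Its flux through large spheres is zero, because $\int_{\partial\Omega}\partial_n\eta_1\,{\rm d}S=0$. Hence $\nabla^j\eta_2=O(|x|^{-2-j})$. So $\eta=\eta_1+\eta_2$ belongs to $L^2_*$ and has gradient in $L^{6/5}_*$. Lemma \ref{LSch}, applied to $\eta$ minus its local mean, gives the estimate. Uniqueness follows by integration by parts.
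\end{proof}

\subsection{The nonlinear problem}

\begin{proof}[Proof of Proposition \ref{P}]
Let $\mathcal K$ be the set of axisymmetric $X=(v,\eta,\varphi,\tau)$ such that
\begin{gather*}
\dv v=0,\qquad v\cdot n=\partial_n\varphi=\partial_n\tau=0,\qquad\partial_1\eta(P_\pm)=0,\\
\|v\|_\cV\le C_1\delta,\qquad\|\eta\|_\cH\le C_2\delta,\qquad\|(\varphi,\tau)\|\le C_3\delta .
\end{gather*}
The constants $1\le C_1\le C_2\le C_3$ are chosen below. After that, $\delta_0$ is chosen so that $C_3^2\delta_0$ is small. The implicit constants in this proof do not depend on $C_1,C_2,C_3$. The set $\mathcal K$ is convex. By the Arzel\`a--Ascoli theorem and Fatou's lemma, it is compact in $C^1_{\rm loc}(\overline\Omega)$.

\emph{Step 1: the map.} Given $X\in\mathcal K$, define $u,h,T$ by \eqref{ansatz}, and then $\theta$ and $\rho$. We have $\|\tilde h\|_\cH+\|\delta T\|_\cM\lesssim C_3\delta$, where we used $\|T_0\|_\cH\lesssim1$. So Lemma \ref{Lprod} gives
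\begin{equation}\label{small}
\|w\|_\cV+\|\rho u-m_0\|_\cV+\|\theta\rho u-m_0\|_\cV+\|\rho_0u/\theta-m_0\|_\cV\lesssim C_3\delta .
\end{equation}
Use Lemma \ref{Lscalar} with $k=0$ to solve $\Delta z=\dv(\rho u)$, $\partial_nz=0$. Then $\|\nabla z\|_\cV\lesssim C_3\delta$, so $m=\rho u-\nabla z$ is admissible. The fields $u_0$, $\nabla\varphi$, $\nabla\eta$ and $\nabla T$ vanish at $P_\pm$. Hence $\nabla h(P_\pm)=0$, and \eqref{hyp} holds.

Define $X^\sharp=(v^\sharp,\eta^\sharp,\varphi^\sharp,\tau^\sharp)$ as follows. The field $v^\sharp$ is $\delta$ times the field of Lemma \ref{Lv}. The function $\eta^\sharp$ is given by Lemma \ref{Lp}, with $A$ from \eqref{A}. The pair $(\varphi^\sharp,\tau^\sharp)$ is given by Lemma \ref{Lcpl}, with $F,f$ from \eqref{Ff}. All the data are computed from $X$.

\emph{Step 2: $X^\sharp\in\mathcal K$.} Lemma \ref{Lv} gives $\|v^\sharp\|_\cV\lesssim\delta$. This fixes $C_1$.

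For $z,\tilde z\in\{u_0,v,w\}$, and with $n$ extended smoothly,
\[
\dv(z\cdot\nabla\tilde z)=\partial_iz_j\,\partial_j\tilde z_i+z\cdot\nabla\dv\tilde z,\qquad
(z\cdot\nabla\tilde z)\cdot n=-(z\cdot\nabla n)\cdot\tilde z\ \text{ on }\partial\Omega .
\]
Here $\dv\tilde z$ is $\dv u_0$, $0$ or $\Delta\varphi$, so it lies in $Y^1_{6/5}$. Also $\|\delta T\nabla h\|_{Y^1_{6/5}}\lesssim\delta$. Lemmas \ref{Lprod} and \ref{Lp} give
\[
\|\eta^\sharp\|_\cH\lesssim C_1\delta+C_3^2\delta^2+\delta\lesssim C_1\delta .
\]
This fixes $C_2$. Since $A(P_\pm)=0$, we also have $\partial_1\eta^\sharp(P_\pm)=0$.

Next, $\theta\rho u=\rho_0{\rm e}^{\e\tilde h}(u_0+w)$, and
\[
\rho_0(w+\e\tilde hu_0)=a\nabla\varphi+\rho_0v+\e\eta m_0 .
\]
Together with $\|\theta-1\|_{Y^0_\infty}\lesssim\delta$, this shows that
\[
\|\theta\rho u-m_0-a\nabla\varphi\|_{Y^0_\infty}+\|\rho u-m_0-a\nabla\varphi\|_{Y^0_\infty}\lesssim C_2\delta+C_3^2\delta^2 .
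\]
Insert this bound and \eqref{small} into \eqref{Ff}. By Lemma \ref{Lprod}, $\|T_0\|_\cH\lesssim1$ and $\delta\le k$,
\[
\|F\|_{Y^1_{6/5}}+\|f\|_{Y^0_{6/5}}\lesssim C_2\delta+C_3^2\delta^2\lesssim C_2\delta .
\]
Lemma \ref{Lcpl} now fixes $C_3$.

\emph{Step 3: continuity.} Let $X_i\to X$ in $\mathcal K$. By the uniform bounds, every subsequence has a further subsequence along which $m_i$, $q_i$ and $X_i^\sharp$ converge locally uniformly. The limits obey the same bounds and solve, in distributions, the linear problems associated with $X$. Each elliptic problem has only one solution with these bounds. The limit of $q_i$ satisfies $\partial_\sigma q=H$, and it vanishes upstream by the uniform decay in Lemma \ref{Ltr}. So it is given by \eqref{q}. Hence $X_i^\sharp\to X^\sharp$.

\emph{Step 4: the fixed point.} The Schauder--Tychonoff theorem gives $X\in\mathcal K$ with $X=X^\sharp$. Then \eqref{cpl} holds, and so do the first and third equations of \eqref{ref}. In particular $\dv(\rho u)=0$ and $m=\rho u$. The field
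\[
E=u\cdot\nabla u+\theta\nabla h=\nabla\eta+A
\]
is continuous, square integrable, solenoidal and tangent to $\partial\Omega$. Since $\curl u=\delta\rho qx^\perp$, identity \eqref{vort} gives $\curl E=0$ off the axis. As $E$ is continuous, the same holds in all of $\Omega$. Because $\Omega$ is simply connected, $E$ is a gradient, and therefore $E=0$. The conditions \eqref{bc} follow from the norms and from Lemma \ref{Lv}.
\end{proof}

Theorem \ref{T1} follows from Proposition \ref{P}, the embedding $Y^j_\infty\subset C^{j,1/4}$ and Lemma \ref{Lcoord}.

\section{The drag}

\subsection{Proof of Theorem \ref{T2}}

Put $m=\rho u$, $P=(p-1)/\e$ and $W=(|u|^2+2h)^{1/2}$. Proposition \ref{P} gives $W=1+O(\delta)$. By \eqref{ref},
\begin{equation}\label{Bern}
\dv(mu_1+Pe_1)=0,\qquad W\,m\cdot\nabla W=-\delta T\,m\cdot\nabla h .
\end{equation}
The function $T\,m\cdot\nabla h$ is bounded in $L^1$, since $T\in L^6$ and $\nabla h\in L^{6/5}$.

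Consider the field $G=m(u_1-W)+Pe_1$. It satisfies $\dv G=-m\cdot\nabla W$, and $G\cdot n=Pn_1$ on $\partial\Omega$. Far from the body,
\[
u_1-W=-\frac{2h+|u'|^2}{u_1+W},\qquad\frac{2m_1}{u_1+W}=1+O(|h|+|T|+|u'|^2),\qquad P=h+O(h^2).
\]
The terms linear in $h$ cancel. Hence $|G|\lesssim h^2+|u'|^2+|Th|$ there, and $G\in L^{3/2}$. The gradient of a standard cutoff at radius $R$ is bounded in $L^3$, so the divergence theorem has no contribution from infinity. Therefore
\begin{equation}\label{D1}
D=-\int_\Omega m\cdot\nabla W\,{\rm d}x=\delta\int_\Omega\frac{T\,m\cdot\nabla h}{W}\,{\rm d}x .
\end{equation}

Multiply the third equation of \eqref{ref} by $T/\theta$ and integrate. The convection term is $k\,m\cdot\nabla\Phi(T)$ with $\Phi(T)=O(T^2)\in L^3$, so its integral vanishes by \eqref{flux}. Since $\nabla(T/\theta)=\nabla T/\theta^2$, we obtain
\begin{equation}\label{D2}
\int_\Omega T\,m\cdot\nabla h\,{\rm d}x=\int_\Omega\frac{|\nabla T|^2}{\theta^2}\,{\rm d}x .
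\end{equation}

On a streamline with $\psi>0$, the function $\partial_\sigma W$ is integrable. This follows from \eqref{Bern} and from \eqref{ring} with $p=6$ and $p=6/5$. So $W$ tends to $1$ upstream and to a limit $W_+(\psi)$ downstream. Since $h$ and $u'$ tend to zero, $u\to W_+e_1$ downstream. By \eqref{coord},
\begin{align*}
\int_\Omega m\cdot\nabla W\,{\rm d}x&=2\pi\int_0^\infty(W_+-1)\,{\rm d}\psi,\\
\int_\Omega W\,m\cdot\nabla W\,{\rm d}x&=\pi\int_0^\infty(W_+^2-1)\,{\rm d}\psi .
\end{align*}
The identity $2(1-W_+)=(1-W_+^2)+(1-W_+)^2$ and \eqref{Bern}--\eqref{D2} now give both equalities in \eqref{drag}.

We have $W,\theta=1+O(\delta)$ and $\|\nabla T-\nabla T_0\|_{L^2}\lesssim\delta$. So \eqref{D1} and \eqref{D2} give $D=\delta\mathcal E+O(\delta^2)$. The upper bound for $\mathcal E$ follows from Lemma \ref{Lscalar}.

Suppose that $\mathcal E\to0$ along a convergent sequence in $[0,\e_1]\times[0,K]$. Passing to the limit in \eqref{T0}, we find $m_0\cdot\nabla h_0=0$ for the limit flow. On the upstream axis this says that $u_{0,1}^3$ is constant. That is impossible, since $u_{0,1}$ tends to $1$ at infinity and vanishes at the pole. Thus $\mathcal E\ge c$, and $D>0$ if $\delta_0$ is small. \hfill$\square$

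\subsection{Proof of Theorem \ref{T3}}

As $U\to0$, the parameters $\e$, $k$ and $\delta$ tend to zero, so Theorems \ref{T1} and \ref{T2} apply. By \eqref{T0} and \eqref{flux},
\[
\mathcal E(\e,k)=\int_\Omega T_0\,m_0\cdot\nabla h_0\,{\rm d}x .
\]
By Lemma \ref{Lpot}, $m_0\cdot\nabla h_0$ converges in $L^{6/5}$ to its value for $\e=0$. By the bound and the uniqueness in Lemma \ref{Lscalar}, $T_0$ converges weakly in $L^6$ to the solution for $\e=k=0$. Hence $\mathcal E(\e,k)\to\mathcal E(0,0)$. Multiplying \eqref{asym} by $\rho_\infty U^2L^2$ gives the stated law.

For the unit sphere, let $R=|x|$, and let $P_1,P_3$ be the Legendre polynomials evaluated at $x_1/R$. For $\e=0$ we have $\phi_0=x_1(1+\frac12R^{-3})$. A computation gives $u_0\cdot\nabla h_0=f_1P_1+f_3P_3$, with
\[
f_1=\tfrac{18}5R^{-7}-\tfrac94R^{-10},\qquad f_3=-3R^{-4}+\tfrac{12}5R^{-7}-\tfrac34R^{-10}.
\]
Use $\Delta(R^{-j}P_l)=(j(j-1)-l(l+1))R^{-j-2}P_l$ and the Neumann condition at $R=1$. For $k=0$ we find $T_0=t_1P_1+t_3P_3$, where
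\begin{align*}
t_1&=\tfrac13R^{-2}-\tfrac15R^{-5}+\tfrac1{24}R^{-8},\\
t_3&=-\tfrac3{10}R^{-2}+\tfrac{27}{55}R^{-4}-\tfrac3{10}R^{-5}+\tfrac3{176}R^{-8}.
\end{align*}
Therefore
\[
\mathcal E(0,0)=\sum_{l=1,3}\frac{4\pi}{2l+1}\int_1^\infty t_lf_lR^2\,{\rm d}R
=\frac{4\pi}3\cdot\frac{193}{2400}+\frac{4\pi}7\cdot\frac{21273}{193600}=\frac{74057\,\pi}{435600}.
\]
This completes the proof. \hfill$\square$

\section{Appendix}

We begin with the spaces $Y^j_p$.

\begin{lemma}\label{LY}
{\rm(i)} The norm $|\cdot|_{j,y}$ lies between the local $C^{j,1/4}$ and $C^{j,1/2}$ norms. It satisfies $|fg|_{j,y}\lesssim|f|_{j,y}|g|_{j,y}$ and $|\nabla f|_{j,y}\lesssim|f|_{j+1,y}$. Composition with a smooth function is Lipschitz on bounded sets.

{\rm(ii)} Changing the radius of the balls gives equivalent norms on $Y^j_p$, and $Y^j_p\subset Y^j_{\tilde p}$ for $p\le\tilde p$. Functions in $Y^j_p$ extend to $\R^3$ with comparable norm, and axial symmetry can be preserved.

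{\rm(iii)} If $f$ is defined on $\R^3$ and vanishes on the axis, then $|f(x)|\lesssim r^{1/2}|f|_{0,x}$.

{\rm(iv)} Let $f$ be axisymmetric and $p<\infty$. If the points $x^i$, $i\in\mathbb Z$, satisfy $|x^i_1-i|\lesssim1$ and $\jb{r(x^i)}\sim R$, then
\begin{equation}\label{ring}
\Big(\sum_i\jb i^{p/8}|f|_{j,x^i}^p\Big)^{1/p}\lesssim R^{-1/p}\|f\|_{Y^j_p}.
\end{equation}
In particular, $|G|\lesssim\jb r^{-1/2}\|G\|_\cW$ for axisymmetric $G$.
\end{lemma}

\begin{proof}
(i) Multiply or differentiate the decompositions, using $C^{j+1,1/4}\subset C^{j,1/2}$. For compositions, write
\[
\Phi(f)=\Phi(f_1)+(\hat x_2f_2+\hat x_3f_3)\int_0^1\Phi'(f_1+t(f-f_1))\,{\rm d}t .
\]
This bounds $\Phi(f)$. The same bound for $\Phi'$ and the product estimate give the Lipschitz property.

(ii) By a partition of unity, the local norm on a ball is bounded by the integral of $|f|_{j,y}$ over a larger ball. This gives the first two claims. An extension is obtained by patching local decompositions and averaging over the symmetry group.

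(iii) For $r\ge1/2$ there is nothing to prove. For $r<1/2$, the part $f_1$ vanishes on the axis, so it is $O(r^{1/2})$. The other two parts are $O(r)$.

(iv) Up to a constant, $|f|_{j,y}$ is invariant under rotation of $y$. The solid rings obtained by rotating balls of fixed radius around the points $x^i$ have volume comparable to $R$ and bounded overlap. Integration over these rings gives \eqref{ring}. For the last claim, average the decomposition of $G$ over the symmetry group and apply \eqref{ring} with $p=2$ to its first part.
\end{proof}

In the next lemma, $|\cdot|^*_{j,y}$ is the local norm on $B_2(y)$.

\begin{lemma}\label{LSch}
Let $\mathcal L=\Delta$ or $\mathcal L=\dv(a\nabla\,\cdot)$, and let $j\in\{0,1\}$. Suppose that $\mathcal Lz=f$ in $\Omega\cap B_2(y)$ and $\partial_nz=\mu$ on $\partial\Omega\cap B_2(y)$. Then
\[
|z|_{j+2,y}\lesssim|f|^*_{j,y}+|\mu|^*_{j+1,y}+\|z\|_{L^1(\Omega\cap B_2(y))}.
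\]
If $\Delta z=\dv G+f$ in the whole ball $B_2(y)$, then
\[
|z|_{1,y}\lesssim|G|^*_{0,y}+\|f\|_{L^\infty(B_2(y))}+\|z\|_{L^1(B_2(y))}.
\]
\end{lemma}

\begin{proof}
Decompose $f$ and $\mu$ as in the definition of the norms. For $i=2,3$, classical Schauder theory \cite{GT} gives solutions $z_i\in C^{j+2,1/4}$ of $\mathcal Lz_i=f_i$, $\partial_nz_i=\mu_i$ in $\Omega\cap B_{3/2}(y)$, with the corresponding bounds. Then $z_1=z-\sum_{i=2,3}\hat x_iz_i$ satisfies
\[
\mathcal Lz_1=f_1-\sum_i[\mathcal L,\hat x_i]z_i\in C^{j,1/2},\qquad
\partial_nz_1=\mu_1-\sum_i(\partial_n\hat x_i)z_i\in C^{j+1,1/2},
\]
because the commutators have order one. The Schauder estimate with exponent $1/2$ bounds $z_1$ in $C^{j+2,1/2}$.

For the second statement, solve $\Delta z_i=\dv G_i$ with $z_i\in C^{1,1/4}$. Then $\Delta z_1-\dv G_1$ is bounded, and hence $z_1\in C^{1,1/2}$.
\end{proof}

\begin{lemma}\label{Lmult}
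Let $M$ be smooth on $\R^3\setminus\{0\}$, with $|\xi^\gamma\partial^\gamma M(\xi)|\lesssim1$ for $\gamma\in\{0,1\}^3$. Then the Fourier multiplier $M$ is bounded on $L^{6/5}_*(\R^3)$. Furthermore, on $\R^3$ and on $\Omega$,
\begin{equation}\label{Sob}
\|z\|_{L^2_*}\lesssim\|\nabla z\|_{L^{6/5}_*},\qquad\|z\|_{L^6_*}\lesssim\|\nabla z\|_{L^2_*},
\end{equation}
whenever $z\in L^p$ for some $p<\infty$.
\end{lemma}

\begin{proof}
By the weighted Marcinkiewicz theorem of Kurtz \cite{Ku}, such a multiplier is bounded on weighted $L^p$, $1<p<\infty$, if the weight satisfies the $A_p$ condition over all rectangles parallel to the axes. Here the weight is $\jb x^{3/20}$. It is an $A_{6/5}$ weight in each variable, uniformly in the others, because $0<3/20<1/5$. So the theorem applies. The inequalities \eqref{Sob} follow from Sobolev's inequality for $\jb x^{1/8}z$ and Hardy's inequality.
\end{proof}

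The last lemma is a uniform version of the decay estimate of \cite{FG}.

\begin{lemma}\label{Lpot}
For $0\le\e\le\e_1$, the potential $\phi_0$ is axisymmetric and
\[
|\nabla^j(\phi_0-x_1)|\le C_j\jb x^{-2-j},\qquad j\ge0,
\]
with $C_j$ independent of $\e$. It depends continuously on $\e$ in $C^\infty_{\rm loc}(\overline\Omega)$.
\end{lemma}

\begin{proof}
The symmetry follows from uniqueness. We have $\e|u_0|^2\le1-c$ with $c>0$ independent of $\e$. On this convex set of velocities, the derivative of $u\mapsto{\rm e}^{\e(1-|u|^2)/2}u$ is uniformly elliptic. So $z=\phi_0-x_1$ solves a uniformly elliptic equation in divergence form, with conormal data $-n_1$. The energy estimate and regularity theory \cite{GT} bound all its derivatives locally, uniformly in $\e$. Comparison with the Green function \cite{LSW} gives $|z|\lesssim\jb x^{-1}$. Scaled interior estimates then give $|\nabla z|\lesssim\jb x^{-2}$.

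Extend $z$ into $\cB$, extend $m_0$ by zero, and put $a_\infty=I-\e e_1\otimes e_1$. Then in $\R^3$
\[
\dv(a_\infty\nabla z)=\dv(e_1+a_\infty\nabla z-m_0),
\]
and the field on the right is $O(\jb x^{-4})$. The Newtonian representation gives $|z|\lesssim\jb x^{-2}$, and scaled interior estimates bound the derivatives. Continuity in $\e$ follows from compactness and uniqueness.
\end{proof}

\end{document}
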